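\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage{parskip}
\def\ep{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\HH{\mathbb{H}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\H{\mathcal{H}}
\def\L{\mathcal{L}}
\def\M{\mathcal{M}}
\def\1{\mathbf{1}}
\newcommand{\var}{{\rm var}}
\newcommand{\Cap}{\operatorname{cap}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\diam}{\operatorname{diam}}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thms}{Theorem}[subsection]
\newtheorem{lems}[thms]{Lemma}
\newtheorem{cors}[thms]{Corollary}
\theoremstyle{definition}
\newtheorem{rems}[thms]{Remark}
\newtheorem{examp}{Example}[section]

\begin{document}
\title{Fractal curvatures of SLE curves\\ and critical percolation clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
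The fractal Gauss curvature of a planar set is shown to be determined by the second variation of its anisotropic Minkowski content with respect to the gauge body. Neither self-similarity nor curvature bounds are required. As a consequence, the Schramm--Loewner evolutions SLE$_\kappa$, $0<\kappa<8$, and the scaling limit of a critical percolation cluster possess fractal curvature measures, which are constant multiples of their Minkowski content measures. For SLE$_{8/3}$, SLE$_6$ and the percolation cluster the density of the Gauss curvature is computed exactly. In all three cases it equals $(2-D)(4-4\ln 2-D)/4\pi$, where $D$ is the dimension.
\end{abstract}

\section{Introduction}
Fractal curvatures are rescaled limits of the curvature measures $C_k(F(r),\cdot)$ of the parallel sets of a fractal $F$ as $r\to0$. They were introduced by Winter \cite{Wi08} and developed for self-similar sets by Winter and Z\"ahle \cite{WZ13} and by Rataj and Z\"ahle \cite{RZ10}, who identified their densities. There are extensions to random constructions \cite{Za11,RWZ} and to self-conformal sets \cite{Bo12}. All these results start from an iterated function system, to which a renewal or ergodic theorem is applied, and for the lower orders they assume a bound or an integrability condition on the curvatures. The fractals of planar critical phenomena are not generated in this way. For them the Minkowski content, i.e.\ the case $k=2$, has been constructed: see Lawler and Rezaei \cite{LR15} for SLE, and Garban, Pete and Schramm \cite{GPS13} and Miller and Yuan \cite{MY} for percolation clusters and loop ensembles. We are not aware of any result on their Gauss curvature $C_0$, the local form of the Euler characteristic. The closest work concerns the Wiener sausage \cite{RSM09,Gu26b}.

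This paper obtains curvature from volume. Rataj and Winter \cite{RW10,RW13} showed that the Minkowski content controls the boundary area of the parallel sets, which amounts to one derivative with respect to the radius. We take two derivatives with respect to the \emph{shape} of the ball. If a planar set has a Minkowski content for every convex gauge, then all its fractal curvatures exist, and $C_0$ is read off from the second variation of the content at the disc (Section 3). The main tool is a measure on the medial axis which depends continuously on the set. (For first variations of dilation volumes see \cite{KR06}.)

In Section 4 we verify the hypothesis for every SLE$_\kappa$ with $0<\kappa<8$ and for the CLE$_6$ gasket, the scaling limit of a critical percolation cluster. For SLE$_{8/3}$, SLE$_6$ and the gasket the content of a gauge is a power of its logarithmic capacity. This gives an exact law: if $F$ is one of these three sets, of dimension $D=\frac43$, $\frac74$, $\frac{91}{48}$, respectively, and $\mu$ is its Minkowski content measure, then
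$$
r^{D}\,C_0(F(r),\cdot)\ \longrightarrow\ \frac{(2-D)(4-4\ln2-D)}{4\pi}\,\mu\qquad(r\to0).
$$
The convergence holds in $L^1$ for every continuous test function with compact support in the domain, without averaging over $r$. For the other values of $\kappa$ we prove the same convergence but do not evaluate the constant. The second moment arguments follow the schemes of \cite{LR15} and \cite{GPS13}. The use of conformal restriction to find the effect of a small obstacle is familiar, see e.g.\ \cite{DRC06}.

Section 5 contains the numerical values, two elementary checks, and a lower bound for the dimension which follows from the sign of the curvature.

\section{Basic notions}
\subsection{Curvature measures of parallel sets}
We identify $\R^2$ with $\C$. The symbols $B$, $\D$, $\HH$ and $\L$ denote the closed unit disc, the open unit disc, the upper half-plane and Lebesgue measure. For a measure $\nu$ we write $\nu(f)=\int f\,d\nu$. For a closed set $K$ put $K(r):=\{x:d(x,K)\le r\}$, and for $x\notin K$ let $N_K(x)$ be the set of unit vectors pointing from $x$ to its nearest points in $K$. A number $r>0$ is \emph{regular} if $0\notin\conv N_K(x)$ whenever $d(x,K)=r$. In the plane almost all $r$ are regular (Fu \cite{Fu85}).

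For regular $r$ the \emph{curvature measures} $C_k(K(r),\cdot)$ are defined, see \cite{Za11,RZ10}. Here $C_2$ is Lebesgue measure on $K(r)$, $C_1$ is one half of the length measure $\H^1$ on $\partial K(r)$, and $C_0$ is a signed measure whose total mass, for compact $K$, is the Euler characteristic of $K(r)$. These measures are motion covariant, homogeneous of degree $k$ and locally determined; locality allows $K$ to be unbounded. The variation measures are denoted by $C_k^{\var}$. If compact sets $K_n$ converge to $K$ in the Hausdorff metric and $r$ is regular for $K$, then $r$ is regular for almost all $K_n$ and
\begin{equation}\label{cont}
C_k(K_n(r),\cdot)\to C_k(K(r),\cdot)\quad\text{weakly}.
\end{equation}
(See \cite{RSM09}. The closures of the complements have reach bounded from below, so that \cite[5.9]{Fe59} applies.) This also yields the measurability needed below.

Let $Y$ be finite. For all but finitely many $r$ the boundary $\partial Y(r)$ consists of circular arcs meeting at \emph{corners} $x$, where $N_Y(x)=\{u,v\}$ with an angle $\phi(x)\in(0,\pi)$ between $u$ and $v$. Then
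\begin{equation}\label{finite}
2\pi\,C_0(Y(r),\cdot)=r^{-1}\H^1(\partial Y(r)\cap\cdot)-\sum_{\text{corners }x}\phi(x)\,\delta_x .
\end{equation}
Moreover, for any compact set $Q$,
\begin{equation}\label{sectors}
r^{-1}\H^1(\partial Y(r)\cap Q)+\sum_{\text{corners }x\in Q}\sin\phi(x)\le 2r^{-2}\L(Q(r)).
\end{equation}
Indeed, let $x\in\partial Y(r)$ and $d(x',Y)\ge r$. Then $|x'-x-ru|^2\ge r^2$ for $u\in N_Y(x)$. Expanding and taking convex combinations gives $|x'-x-p|\ge|p|$ for $p\in r\conv N_Y(x)$. So $x$ is the unique point of $\{d(\cdot,Y)\ge r\}$ nearest to $x+tp$, $0<t<1$. Therefore the sectors spanned by the arcs and the triangles $\conv\{x,x+ru,x+rv\}$ at the corners have disjoint interiors. Adding their areas yields \eqref{sectors}.

\subsection{Anisotropic Minkowski contents}
A \emph{gauge} is a compact convex set $A$ with $0$ in its interior. Put
$$
I_x(K,A):=\frac1{2\pi}\int_0^{2\pi}\1\{K\cap(x+e^{i\vartheta}A)\ne\emptyset\}\,d\vartheta,\qquad V_K(f,A):=\int f(x)\,I_x(K,A)\,dx .
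$$
Let $U$ be open and $0\le D<2$. Throughout we write
$$\beta:=2-D.$$
A random closed set $F$ has \emph{anisotropic content $(\mu,\M)$ of dimension $D$ in $U$} if $\mu$ is a random Radon measure on $U$, not a.s.\ zero, and $\M$ is a function on gauges with $\M(B)=1$, such that for all gauges $A$ and all $f\in C_c(U)$
\begin{equation}\label{M}
r^{-\beta}\,V_F(f,rA)\to\M(A)\,\mu(f)\quad\text{in }L^1(\P)\text{ as }r\to0 .
\end{equation}
Deterministic sets are included. The choice $A=B$ shows that $\mu$ is the local Minkowski content of $F$.

\subsection{SLE and critical percolation}\label{ssec:models}
Let $\gamma$ be chordal SLE$_\kappa$, $0<\kappa<8$. It has dimension $D=1+\kappa/8$. Suppose that it runs in a simply connected domain $G$, and let $z\in G$. Map $G$ conformally onto $\D$ with $z\mapsto0$. We denote by $R_G(z)$ the conformal radius, and by $2\theta$ the length of the counterclockwise arc from the image of the starting point to that of the target. Put $S(\theta):=(\sin\theta)^{8/\kappa-1}$. Besides conformal invariance, the domain Markov property, continuity and transience, we use the following known facts.

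\begin{itemize}
\item[(S1)] (\cite{LZ13}, \cite[Section 4]{LR15}) Let $G=\D$, $z=0$. Let $\sigma_t$ be the time at which the remaining domain contains $0$ and has conformal radius $e^{-t}$ there, and let $\theta_t$ be the angle at this time. There is $b_\kappa>0$ such that, as $t\to\infty$, uniformly in $\theta,\vartheta\in(0,\pi)$,
$$\P_\theta(\sigma_t<\infty,\ \theta_t\in d\vartheta)=(b_\kappa+o(1))\,e^{-\beta t}S(\theta)\sin\vartheta\,d\vartheta .$$
\item[(S2)] (\cite{ReZ17}) For $\gamma$ in $\HH$ from $0$ to $\infty$, distinct $z_1,\dots,z_n\in\HH$ and $l_j:=d(z_j,\{0,z_1,\dots,z_{j-1}\})$,
$$\P\big(d(z_j,\gamma)\le r_j\text{ for all }j\big)\le C_n\prod_{j}(r_j/l_j)^\beta .$$
\item[(S3)] (\cite[Theorem 1.1]{LR15}) For the same curve there is a.s.\ a continuous, strictly increasing function $\Theta$ such that $r^{-\beta}\L(\gamma[s,t](r))\to\Theta_t-\Theta_s$ for all $s<t$.
\item[(S4)] (\emph{Restriction}, \cite{LSW03}) Let $\kappa=8/3$, and let $\gamma$ run in $\D$ from $a$ to $b$. If $G\subset\D$ is simply connected and agrees with $\D$ near $a$ and $b$, then $\gamma$ stays in $G$ with probability $(|a-b|^2H_G(a,b))^{5/8}$, and given this event it is SLE$_{8/3}$ in $G$. Here $H_G$ is the boundary Poisson kernel, normalized by $H_\D(a,b)=|a-b|^{-2}$.
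\item[(S5)] (\emph{Locality}, \cite{LSW01,Du04,Zh04}) Let $A\subset\D$ be a closed Jordan domain. Radial SLE$_6$ towards an interior point of $A$, stopped on hitting $A$, is up to time change a conformally invariant process in $\D\setminus A$. Chordal SLE$_6$ agrees with the radial process until the two targets are disconnected.
\end{itemize}

The interfaces of critical site percolation on the triangular lattice with open boundary condition converge to the conformal loop ensemble CLE$_6$ (Camia and Newman \cite{CN06}). Its \emph{gasket} is the closed set of points around which no loop has nonzero winding number. It describes the open cluster of the boundary and has dimension $D=91/48$. We need the following facts, with $\beta=5/48$.

\begin{itemize}
\item[(P1)] In $\D$ the gasket misses a closed Jordan domain $A$ if and only if the radial SLE$_6$ exploration closes a loop of prescribed orientation around $A$ before it hits $A$ \cite{LSW02,SSW09}. The probability $p(\rho)$ that the gasket meets $\rho B$ is the limiting probability of an open crossing of the annulus, and
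$$p(\rho)\sim\sqrt{3/2}\;\rho^{\beta}\qquad(\rho\to0)$$
by Cardy's annulus formula, proved by Sun, Xu and Zhuang \cite{SXZ24}.
\item[(P2)] (\cite[Theorem 5.4]{Sh09}, see also \cite{GMQ21}) Let $O$ be an open disc in the domain. Condition on the loops which are not contained in $O$, and remove the closure of their union from $O$. The other loops form independent CLE$_6$ in the remaining components.
\end{itemize}

\section{Curvatures versus anisotropic contents}
\subsection{Existence of fractal curvatures -- formulation of the general result}
For $l\in\mathbb N$ and small $|\ep|$ consider the gauges
$$A_{l,\ep}:=\{se^{i\theta}:\ 0\le s\le e^{-\ep\cos l\theta}\}.$$
We also need the following continuous functions on $[0,\pi]$:
$$\omega_0(\phi):=\frac\phi2\cot\frac\phi2,\qquad \omega_l(\phi):=\frac{1-\cos l\phi}{1-\cos\phi},\quad l\ge1 .$$

\begin{thms}\label{general}
Suppose that $F$ has anisotropic content $(\mu,\M)$ of dimension $D$ in $U$.
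\begin{itemize}
\item[\rm(i)] The limits $\M_l:=\lim_{\ep\to0}\ep^{-2}(\M(A_{l,\ep})-1)$ exist, and there is a unique finite measure $\nu\ge0$ on $[0,\pi]$ with
$$\nu(\omega_l)=4\M_l-\beta^2,\qquad l\ge1 .$$
\item[\rm(ii)] Put $c_2:=1$, $c_1:=\beta/2$ and $c_0:=(\beta-\nu(\omega_0))/2\pi$. Then for $k=0,1,2$ and $f\in C_c(U)$,
$$\lim_{\rho\to0}\E\int_\rho^{e\rho}\big|r^{D-k}C_k(F(r),f)-c_k\,\mu(f)\big|\,\frac{dr}r=0 .$$
\item[\rm(iii)] If $U$ and the law of $F$ are invariant under the dilations $x\mapsto\lambda x$, $\lambda>0$, then every fixed $r$ is a.s.\ regular, and
$$r^{D-k}C_k(F(r),f)\to c_k\,\mu(f)\quad\text{in }L^1(\P)\text{ as }r\to0 .$$
\end{itemize}
\end{thms}

\begin{rems}
Assertion (ii) implies convergence of the logarithmic averages over $r$ used in \cite{Wi08,RZ10}. Thus $c_k\mu$ is the $k$-th \emph{fractal curvature measure} of $F$, and $c_k$ is its density. The measure $\nu$ arises as the limiting distribution of the corner angles of $F(r)$, a corner of angle $\phi$ being weighted by $2\tan(\phi/2)$.
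\end{rems}

Let $\Cap A$ be the logarithmic capacity, so that $\Cap B=1$.

\begin{cors}\label{caplaw}
If in Theorem \ref{general} we have $\M(A)=(\Cap A)^\beta$ for all gauges, then
$$\nu(d\phi)=\frac\beta\pi\big(2-\beta(1-\cos\phi)\big)\,d\phi\qquad\text{and}\qquad c_0=\frac{(2-D)(4-4\ln2-D)}{4\pi}.$$
\end{cors}

\begin{proof}
The harmonic function
$$h(se^{i\theta}):=\ln s+\ep s^{-l}\cos l\theta-\tfrac12\,l\ep^2s^{-2l}\cos2l\theta$$
equals $\frac12l\ep^2+O(\ep^3)$ on $\partial A_{l,\ep}$. Its difference with the Green function of the exterior of $A_{l,\ep}$ is bounded and has the value $\ln\Cap A_{l,\ep}$ at infinity. By the maximum principle $\ln\Cap A_{l,\ep}=\frac12l\ep^2+O(\ep^3)$. Hence $\M_l=\beta l/2$ and $\nu(\omega_l)=\beta(2l-\beta)$. The stated measure has these moments, since
$$\int_0^\pi\omega_l\,d\phi=\pi l,\qquad\int_0^\pi\omega_l(\phi)(1-\cos\phi)\,d\phi=\pi .$$
Finally, $\int_0^\pi\omega_0\,d\phi=\pi\ln2$ and $\int_0^\pi\omega_0(\phi)(1-\cos\phi)\,d\phi=\frac12\int_0^\pi\phi\sin\phi\,d\phi=\frac\pi2$. This gives $2\pi c_0=\beta(1-2\ln2+\beta/2)$.
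\end{proof}

\subsection{An associated measure on the medial axis}
Fix a smooth function $g$ on the unit circle, with angular derivative $g'$. For small $|\ep|$ put
$$h_\ep(\xi):=\ln|\xi|+\ep\,g(\xi/|\xi|),\qquad \ell_{K,\ep}(x):=\min_{y\in K}h_\ep(y-x),\qquad\ell_K:=\ell_{K,0}=\ln d(\cdot,K),$$
with the value $-\infty$ on $K$. If the minimum is attained at a point $y$ in direction $u$ from $x$, then the gradient of $h_\ep(y-\cdot)$ at $x$ equals
$$-e^{-\ell_{K,\ep}(x)}P_\ep(u),\qquad\text{where}\quad P_\ep(u):=e^{\ep g(u)}(1+i\ep g'(u))\,u .$$
As $\ep\to0$, $P_\ep$ tends to the identity in $C^2$. So it parametrizes a strictly convex curve, and
\begin{equation}\label{chord}
\big|P_\ep(u)-P_\ep(v)-(u-v)\big|\le C|\ep|\,|u-v| .
\end{equation}

Let $Y$ be finite and write $\ell=\ell_{Y,\ep}$. At a point with two or three minimizers the corresponding gradients are affinely independent. Hence the points with exactly two minimizers form smooth curves, the \emph{edges}, and the points with more minimizers are isolated. Let $\mathcal P$ be the compact space of unordered pairs $\{u,v\}$ of unit vectors, $u=v$ being allowed, and let $\phi\in[0,\pi]$ be the angle of a pair. We define $m_{Y,\ep}$ as the measure
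$$e^{\ell(x)}\,|P_\ep(u)-P_\ep(v)|\,\H^1(dx)$$
on the edges, lifted to $Y^c\times\mathcal P$ by attaching to $x$ its two minimizing directions $u,v$.

Let $W_\ep(u,v)$ be the orthogonal projection onto the line spanned by $P_\ep(u)-P_\ep(v)$. The function $W:=W_0$ extends continuously to $\mathcal P$, where $W(u,u)$ is the projection onto $\R\,iu$. By \eqref{chord}, $W_\ep\to W$ uniformly. Adding up the jumps of $\nabla\ell$ across the edges we obtain the distributional Hessian on $Y^c$,
\begin{equation}\label{hess}
D^2\ell=(D^2h_\ep)(y(x)-x)\,dx-e^{-2\ell}\,W_\ep\,m_{Y,\ep}.
\end{equation}
Here $y(x)$ is the a.e.\ unique minimizer, and the last term is projected to the $x$-plane. Take the trace and test with cut-off functions on discs of radius $a/2$. Since $|\nabla\ell|\le C/d(\cdot,Y)$, this gives, for $0<a<b$,
\begin{equation}\label{mass}
m_{Y,\ep}\big(\{|x|\le R,\ a\le d(x,Y)\le b\}\big)\le C(R,a,b),
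\end{equation}
uniformly in $Y$ and $\ep$.

\begin{lems}\label{stable}
For every nonempty compact $K$ there is a Radon measure $m_K$ on $K^c\times\mathcal P$, independent of $g$, such that $m_{Y_n,\ep_n}\to m_K$ vaguely whenever finite sets $Y_n$ converge to $K$ and $\ep_n\to0$.
\end{lems}

\begin{proof}
We have $\ell_{Y_n,\ep_n}\to\ell_K$ locally uniformly on $K^c$. If $x_n\to x\notin K$, then every limit of minimizing directions at $x_n$ lies in $N_K(x)$. Since $N_K(x)$ is a singleton for almost all $x$, the first term on the right of \eqref{hess} converges locally boundedly to a matrix function $H_K$ which depends only on $K$.

By \eqref{mass} it suffices to identify a subsequential limit $m$. It is concentrated on the set where $\{u,v\}\subset N_K(x)$, and
\begin{equation}\label{hesslim}
e^{-2\ell_K}\,W\,m=H_K\,dx-D^2\ell_K
\end{equation}
after projection to the $x$-plane. Thus $\nabla\ell_K$ has locally bounded variation. Taking traces, we see that the $x$-marginal of $m$ is determined by $K$. It has no atoms, because $\nabla\ell_K$ is locally bounded. It remains to determine the pair $\{u,v\}$ over each $x$.

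If $N_K(x)$ has one element, there is no choice. The points with three or more nearest points form a countable set, since the convex hulls of their sets of nearest points have nonempty, pairwise disjoint interiors. They carry no mass.

Let $J$ be the set of points with $N_K(x)=\{u,v\}$, $u\neq v$. At $x\in J$ the field $\nabla\ell_K$ has the approximate limits $-u/d(x,K)$ and $-v/d(x,K)$ on the two sides of the line through $x$ orthogonal to $u-v$. So $J$ is a Lebesgue null set contained in the jump set of $\nabla\ell_K$, and on $J$ the measure $D^2\ell_K$ is a scalar measure times $W(u,v)$ (see \cite[Sections 3.7 and 3.9]{AFP00}). Evaluate the quadratic forms in \eqref{hesslim} on a unit vector $\tau(x)$ orthogonal to $u-v$. The right side vanishes on $J$. On the other hand $\langle W(u,u)\tau,\tau\rangle>0$ and $\langle W(v,v)\tau,\tau\rangle>0$, since neither $iu$ nor $iv$ is parallel to $u-v$. Hence the pairs $\{u,u\}$ and $\{v,v\}$ carry no mass over $J$, and $m$ is unique.
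\end{proof}

A diagonal argument shows that $m_K$ depends continuously on $K$. Moreover, $m_Y=m_{Y,0}$ for finite $Y$, and $m_K$ is motion covariant, satisfies \eqref{mass} and is locally determined. By locality it is defined for all closed $K$.

The quantities considered below involve only points $x$ in a fixed bounded set and distances below a fixed bound. So they depend only on the part of $K$ in a fixed large disc, and they vanish if this part is empty. Suprema over all closed sets may therefore be taken over the \emph{compact} space $\mathcal K$ of nonempty compact subsets of that disc.

\begin{lems}\label{curv}
Let $k\in\{0,1\}$, $f\in C_c(\C)$, $\psi\in C_c(\R)$ and $0<a<b$.
\begin{itemize}
\item[\rm(i)] $\sup_K\int_a^bC_k^{\var}(K(r),B)\,dr<\infty$.
\item[\rm(ii)] The functions $r\mapsto C_k(K(r),f)$, $K$ closed, form a relatively compact subset of $L^1[a,b]$.
\item[\rm(iii)] For every closed $K$,
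\begin{align*}
2\int\psi(t)\,e^{t}\,C_1(K(e^t),f)\,dt&=\int f\,\psi(\ell_K)\,dx,\\
2\pi\int\psi(t)\,e^{2t}\,C_0(K(e^t),f)\,dt&=\int f\,\psi(\ell_K)\,dx-\int f\,\psi(\ell_K)\,\omega_0(\phi)\,dm_K .
\end{align*}
\end{itemize}
\end{lems}

\begin{proof}
Let first $K=Y$ be finite. Along an edge, $d(\cdot,Y)$ changes with speed $\cos(\phi/2)$, and $m_Y=2d(\cdot,Y)\sin(\phi/2)\,\H^1$. So (iii) follows from \eqref{finite} and the coarea formula.

Let $Q$ be compact and $\delta>0$. By \eqref{sectors}, the arcs and the corners with $\phi\le\pi-\delta$ contribute at most a constant $C_\delta$ to $C_k^{\var}(Y(r),Q)$ for $r\in[a,b]$. By the coarea formula and \eqref{mass}, the contribution of the other corners has integral at most $C\omega_0(\pi-\delta)\le C'\delta$ over $[a,b]$. Hence the functions $r\mapsto C_k^{\var}(Y(r),Q)$, $Y$ finite, are uniformly integrable on $[a,b]$.

Now let finite sets $Y_n$ converge to $K\in\mathcal K$. By \eqref{cont}, $C_k(Y_n(r),f)\to C_k(K(r),f)$ for almost all $r$, and thus in $L^1[a,b]$. Together with Lemma \ref{stable} this proves (iii). By a diagonal argument the map $K\mapsto C_k(K(\cdot),f)$ is continuous from $\mathcal K$ to $L^1[a,b]$, which proves (ii). Assertion (i) follows from Fatou's lemma and the lower semicontinuity of the variation on open sets.
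\end{proof}

Integrated bounds related to (i), for the number of holes, appear in \cite{Gu26a}.

\subsection{The second variation -- proof of the theorem}
Fix a continuous radial function $f_0\ge0$ with support in $B$ and integral one. For $l\ge1$ and $\psi\in C_c^\infty(\R)$ define
\begin{align*}
\Phi_\ep(K,f):={}&\frac4{\ep^2}\int\psi(t)\big(V_K(f,e^tA_{l,\ep})-V_K(f,e^tB)\big)\,dt\\
&+\int f\,\psi'(\ell_K)\,dx-\int f\,\psi(\ell_K)\,\omega_l(\phi)\,dm_K .
\end{align*}

\begin{lems}\label{second}
$\sup_K|\Phi_\ep(K,f_0)|\to0$ as $\ep\to0$.
\end{lems}

\begin{proof}
Take $g(e^{i\theta}):=\cos l\theta$ and $\Psi(t):=\int_t^\infty\psi$. The inequality $\ell_{K,\ep}(x)\le t$ means that $K$ meets $x+e^tA_{l,\ep}$. Hence
$$w_K(\ep):=\int f_0\,\Psi(\ell_{K,\ep})\,dx=\int\psi(t)\int f_0(x)\,\1\{K\cap(x+e^tA_{l,\ep})\neq\emptyset\}\,dx\,dt .$$
This is a continuous function of $K\in\mathcal K$.

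For finite $Y$ the function $\ep\mapsto\ell_{Y,\ep}(x)$ is a minimum of affine functions. Its slope is $g(u)$, where $u$ is the minimizing direction. The slope drops by $|g(u)-g(v)|$ when an edge passes $x$, and an edge moves with normal speed $e^{\ell}|g(u)-g(v)|/|P_\ep(u)-P_\ep(v)|$. Therefore the distributional second derivative of $w_Y$ is the function
$$q(Y,\ep):=-\int f_0\,\psi'(\ell_{Y,\ep})\,g(u)^2\,dx+\int f_0\,\psi(\ell_{Y,\ep})\,\frac{(g(u)-g(v))^2}{|P_\ep(u)-P_\ep(v)|^2}\,dm_{Y,\ep},$$
which is bounded by \eqref{chord} and \eqref{mass}.

Define $q(K)$ by the same formula with $\ep=0$ and with $\ell_K$, $m_K$. The quotient $(g(u)-g(v))^2/|u-v|^2$ extends continuously to $\mathcal P$. So Lemma \ref{stable} and \eqref{chord} give $q(Y_n,\ep_n)\to q(K)$ whenever $Y_n\to K$ and $\ep_n\to0$. Since $\mathcal K$ is compact, it follows that $q$ is continuous on $\mathcal K$ and that $\sup_Y|q(Y,\ep)-q(Y)|\to0$. By Taylor's formula and the density of the finite sets,
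\begin{equation}\label{taylor}
\sup_K\big|\ep^{-2}\big(w_K(\ep)+w_K(-\ep)-2w_K(0)\big)-q(K)\big|\to0 .
\end{equation}
Now average \eqref{taylor} over all rotations of $K$ about the origin. As $f_0$ is radial, this amounts to averaging over the rotations of $g$. The mean of $g(u)^2$ is $\frac12$, and the mean of $(g(u)-g(v))^2/|u-v|^2$ is $\frac12\omega_l(\phi)$. Moreover, $A_{l,-\ep}$ is a rotated copy of $A_{l,\ep}$. Hence the averaged expression equals $\frac12\Phi_\ep(K,f_0)$.
\end{proof}

To pass to small scales we use the following observation. Let $\Phi(K,\cdot)$ be a translation covariant signed measure which is concentrated on $K(R)$ and satisfies $\sup_K\Phi^{\var}(K,B)<\infty$. Write $f^\rho(x):=f(\rho x)$. Then \eqref{M} implies, for $f\in C_c(U)$,
\begin{equation}\label{local}
\limsup_{\rho\to0}\E\big|\rho^D\,\Phi(\rho^{-1}F,f^\rho)\big|\le(R+1)^\beta\,\E\mu(|f|)\,\sup_K|\Phi(K,f_0)| .
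\end{equation}
Indeed, from $f^\rho(x)=\int f^\rho(x)f_0(x-z)\,dz$ we get
$$|\Phi(K,f^\rho)|\le\int_{K(R+1)}\Big(|f^\rho(z)|\,|\Phi(K-z,f_0)|+C\sup_{|x-z|\le1}|f^\rho(x)-f^\rho(z)|\;\Phi^{\var}(K-z,B)\Big)\,dz .$$
Insert $K=\rho^{-1}F$, and use \eqref{M} with $A=B$ and the uniform continuity of $f$. The same proof applies if $\Phi$ depends on a parameter $t\in[0,1]$ and all absolute values and variations are integrated over $t$.

\begin{proof}[Proof of Theorem \ref{general}]
(i) For $f\in C_c(U)$, $\psi\in C_c^\infty(\R)$, $\omega\in C[0,\pi]$ and $K=\rho^{-1}F$ put
$$a_\rho(\psi):=\rho^D\!\int f^\rho\,\psi(\ell_K)\,dx,\qquad b_\rho(\omega):=\rho^D\!\int f^\rho\,\psi(\ell_K)\,\omega(\phi)\,dm_K,\qquad T:=\mu(f)\int\psi(t)e^{\beta t}\,dt .$$
All limits below are taken in $L^1(\P)$. We have $\rho^DV_K(f^\rho,A)=\rho^{-\beta}V_F(f,\rho A)$. So \eqref{M} yields
\begin{equation}\label{alim}
a_\rho(\psi)=-\int\psi'(t)\,\rho^{-\beta}V_F(f,\rho e^tB)\,dt\to\beta T,
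\end{equation}
and likewise $a_\rho(\psi')\to-\beta^2T$. Applying \eqref{local} to $\Phi_\ep$ and using Lemma \ref{second}, we obtain
$$\lim_{\ep\to0}\limsup_{\rho\to0}\E\Big|\Big(4\,\frac{\M(A_{l,\ep})-1}{\ep^2}-\beta^2\Big)T-b_\rho(\omega_l)\Big|=0 .$$
Since $\E|T|>0$ for suitable $f$ and $\psi$, the Cauchy criterion shows that $\M_l$ exists. Consequently, $b_\rho(\omega_l)\to(4\M_l-\beta^2)T$ for all $f$ and $\psi$.

The function $\omega_l$ is a polynomial of degree $l-1$ in $\cos\phi$. So the $\omega_l$, $l\ge1$, span a dense subspace of $C[0,\pi]$, and $\omega_1=1$. For $f,\psi\ge0$ the functionals $b_\rho$ are positive. Hence there is a unique finite measure $\nu\ge0$ with the stated moments. By uniform approximation, which is controlled by \eqref{mass} and \eqref{local},
\begin{equation}\label{blim}
b_\rho(\omega)\to\nu(\omega)\,T\qquad\text{for all }\omega\in C[0,\pi].
\end{equation}

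(ii) The case $k=2$ is \eqref{M}. Let $k\le1$ and $Z(r):=r^{D-k}C_k(F(r),f)$. Lemma \ref{curv} (iii), \eqref{alim} and \eqref{blim} give
$$\int\psi(s)e^{\beta s}Z(\rho e^s)\,ds\to c_k\,\mu(f)\int\psi(s)e^{\beta s}\,ds .$$
Let $\chi_\delta$ be a smooth probability density supported in $[-\delta,\delta]$. It follows that
$$\int\chi_\delta(s)Z(\rho e^{t+s})\,ds\to c_k\,\mu(f),\quad\text{uniformly in }t\in[0,1].$$
To remove the smoothing put
$$\Phi^{t}(K,\cdot):=e^{(D-k)t}C_k(K(e^t),\cdot)-\int\chi_\delta(s)\,e^{(D-k)(t+s)}C_k(K(e^{t+s}),\cdot)\,ds .$$
Mollification converges uniformly on compact subsets of $L^1$. So Lemma \ref{curv} (ii) shows that
$$\sup_K\int_0^1|\Phi^t(K,f_0)|\,dt\to0\qquad(\delta\to0).$$
By Lemma \ref{curv} (i) the integrated version of \eqref{local} applies. Since
$$\rho^D\Phi^t(\rho^{-1}F,f^\rho)=Z(\rho e^t)-\int\chi_\delta(s)Z(\rho e^{t+s})\,ds,$$
assertion (ii) follows.

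(iii) The probability that $r$ is regular does not depend on $r$, and it equals one for almost all $r$ by Fubini's theorem. For $k\le1$ and compact $Q\subset U$ put
$$\eta(r,f):=\E\big|r^{D-k}C_k(F(r),f)-c_k\mu(f)\big|,\qquad \tau(r,Q):=r^{D-k}\,\E\,C_k^{\var}(F(r),Q).$$
By scaling, $\eta(\lambda r,f(\cdot/\lambda))=\lambda^D\eta(r,f)$ and $\tau(\lambda r,\lambda Q)=\lambda^D\tau(r,Q)$. With $Q':=\bigcup_{0\le t\le1}e^tQ$ we infer
$$\tau(r,Q)\le\int_0^1\tau(re^t,Q')\,dt .$$
The right side stays bounded as $r\to0$, by Lemma \ref{curv} (i) and \eqref{M}. Consequently, for small $r$ and $1\le\lambda\le e$,
$$\eta(r,f)\le\eta(\lambda r,f(\cdot/\lambda))\le\eta(\lambda r,f)+C\,\|f(\cdot/\lambda)-f\|_\infty .$$
Average over $\ln\lambda\in[0,\delta]$, let $r\to0$ using (ii), and then let $\delta\to0$.
\end{proof}

\section{Curvatures of conformally invariant fractals}
\subsection{Fractal curvature measures and their densities}
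We come to the \emph{main result}.

\begin{thms}\label{main}
Let $F$ be the trace of chordal SLE$_\kappa$ in $\HH$ from $0$ to $\infty$, with $0<\kappa<8$ and $D=1+\kappa/8$, or the gasket of CLE$_6$ in $\HH$, with $D=91/48$. Let $\mu$ be its local Minkowski content. Then every fixed $r>0$ is a.s.\ regular, and there are constants $c_k$ such that
$$r^{D-k}\,C_k(F(r),f)\to c_k\,\mu(f)\quad\text{in }L^1(\P)\text{ as }r\to0$$
for $k=0,1,2$ and all $f\in C_c(\HH)$. Here $c_2=1$ and $c_1=(2-D)/2$. For SLE$_{8/3}$, SLE$_6$ and the gasket,
$$c_0=\frac{(2-D)(4-4\ln2-D)}{4\pi}.$$
\end{thms}

\begin{rems}
By \eqref{cont} and the regularity of $r$, the random variable $C_k(F(r),f)$ is the limit in law of the same quantity for any lattice approximation of $F$ which converges locally in the Hausdorff sense. The ratios $c_0:c_1:c_2$ do not depend on the approximation.
\end{rems}

The laws of these sets are dilation invariant. In view of Theorem \ref{general} and Corollary \ref{caplaw} it suffices to verify \eqref{M}, with $\M=\Cap^\beta$ in the three special cases. This is done in the next two subsections, using two facts on conformal maps.

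First, let $\varphi:G\to\D$ be conformal with $\varphi(z)=0$, let $A$ be a gauge, and let $\delta:=r/R_G(z)$ be small. By Koebe's distortion theorem,
\begin{equation}\label{koebe}
(1-C\delta)\,\delta\,e^{i\arg\varphi'(z)}A\ \subset\ \varphi(z+rA)\ \subset\ (1+C\delta)\,\delta\,e^{i\arg\varphi'(z)}A .
\end{equation}
The constant $C$ depends only on $A$ and is unchanged when $A$ is rotated. The second fact is as follows.

\begin{lems}\label{annulus}
Let $\varphi$ map $\D\setminus\ep A$ conformally onto $\D\setminus\rho B$, preserving the unit circle, with $\varphi(1)=1$. Then, as $\ep\to0$, uniformly over the rotations of $A$,
$$\rho=\ep\Cap A\,(1+O(\ep)),\qquad |\varphi(w)-w|+|\varphi'(w)-1|=O(\ep)\quad\text{for }|w|=1 .$$
\end{lems}

\begin{proof}
Let $g_A$ be the Green function of the exterior of $A$ with pole at infinity. The harmonic function
$$h(w):=\ln|\varphi(w)|-g_A(w/\ep)-\ln(\ep\Cap A)$$
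is $O(\ep)$ on the unit circle. It equals the constant $\ln(\rho/(\ep\Cap A))$ on $\partial(\ep A)$, and it has zero flux around $\ep A$. If this constant were outside the range of $h$ on the unit circle, a level curve close to $\partial(\ep A)$ would have nonzero flux. So $h=O(\ep)$ everywhere, which gives the first claim. It also shows that $\ln|\varphi(w)/w|=O(\ep)$ for $\frac12\le|w|\le1$. This function vanishes on the unit circle, so reflection and interior gradient estimates give the second claim.
\end{proof}

\subsection{The anisotropic content of SLE}
\begin{lems}\label{onepoint}
For each gauge $A$ there is $c(A)\in(0,\infty)$ such that SLE$_\kappa$ in a simply connected domain $G$ satisfies
\begin{equation}\label{one}
\E\,I_z(\gamma,rA)=\big(r/R_G(z)\big)^\beta\big(c(A)\,S(\theta)+o(1)\big)\qquad\text{as }r/R_G(z)\to0,
\end{equation}
uniformly in $G$, $z$ and the marked boundary points. For $\kappa\in\{8/3,6\}$ we have $c(A)=c(B)(\Cap A)^\beta$.
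\end{lems}

\begin{proof}
By \eqref{koebe} we may assume $G=\D$ and $z=0$. Because of the average over rotations, $P(\theta,\ep):=\E_\theta I_0(\gamma,\ep A)$ depends on the marked points only through $\theta$. Put
$$q(\ep):=\ep^{-\beta}\int_0^\pi P(\vartheta,\ep)\sin\vartheta\,d\vartheta .$$
By (S1) and Koebe's one-quarter theorem, $q$ is bounded away from $0$ and $\infty$ for small $\ep$.

Fix a small $\delta$ and write $\ep=\delta e^{-t}$. The curve can meet a rotated copy of $\ep A$ only if $\sigma_t<\infty$, and only after $\sigma_t$. Apply the Markov property at $\sigma_t$, then \eqref{koebe} and (S1). As $t\to\infty$, uniformly in $\theta$, the quotient $\ep^{-\beta}P(\theta,\ep)/S(\theta)$ lies between the two numbers
$$(b_\kappa+o(1))\,(1\pm C\delta)^\beta\,q\big(\delta(1\pm C\delta)\big).$$
Now let $\delta\to0$ along suitable sequences. The upper limit of the quotient is then at most $b_\kappa\liminf_{\ep\to0}q(\ep)$, and its lower limit is at least $b_\kappa\limsup_{\ep\to0}q(\ep)$. This proves \eqref{one}.

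Let $\kappa\in\{8/3,6\}$, let $\gamma$ run from $a$ to $b$, and take $\varphi$ from Lemma \ref{annulus}. We claim that
\begin{equation}\label{cov}
\P_{a,b}(\gamma\cap\ep A=\emptyset)=\left(\frac{|\varphi'(a)\varphi'(b)|\,|a-b|^2}{|\varphi(a)-\varphi(b)|^2}\right)^{\alpha}\P_{\varphi(a),\varphi(b)}(\gamma\cap\rho B=\emptyset),
\end{equation}
where $\alpha=5/8$ for $\kappa=8/3$ and $\alpha=0$ for $\kappa=6$.

For $\kappa=6$, the curve meets $\ep A$ if and only if it does so before disconnecting $\ep A$ from $b$. So \eqref{cov} follows from (S5).

For $\kappa=8/3$, consider a simply connected $G\subset\D\setminus\ep A$ as in (S4). The kernel $H_G$ is conformally covariant. So (S4) shows that $\varphi$ maps $\P_{a,b}$, restricted to the curves in $G$, to $\P_{\varphi(a),\varphi(b)}$, restricted to the curves in $\varphi(G)$, multiplied by the factor in \eqref{cov}. The curve is simple and touches $\partial\D$ only at $a$ and $b$. Hence countably many such $G$ cover all curves avoiding $\ep A$, and their images cover all curves avoiding $\rho B$. This gives \eqref{cov}.

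Take $a=-1$, $b=1$. By Lemma \ref{annulus} the factor in \eqref{cov} is $1+O(\ep)$, and the angle belonging to $\varphi(a),\varphi(b)$ tends to $\pi/2$. Averaging over the rotations of $A$ we get
$$P(\pi/2,\ep)=(c(B)+o(1))(\ep\Cap A)^\beta+O(\ep).$$
Since $\beta<1$, the last assertion follows.
\end{proof}

\begin{lems}\label{slecontent}
SLE$_\kappa$ in $\HH$ satisfies \eqref{M} with $\M(A)=c(A)/c(B)$.
\end{lems}

\begin{proof}
Let $f\in C_c(\HH)$ have support $Q$. By (S2) the variables $r^{-\beta}\L(\gamma(r)\cap Q)$ are bounded in every $L^n(\P)$. Let $\mu$ be the image of $d\Theta$ under $\gamma$. Cutting the curve into short arcs and using (S3) and transience, we get $r^{-\beta}V_\gamma(f,rB)\to\mu(f)$ almost surely, and hence in $L^1$. Put
$$X_z:=I_z(\gamma,rA)-\M(A)\,I_z(\gamma,rB).$$
It remains to show that
\begin{equation}\label{goal}
r^{-2\beta}\iint f(z)f(w)\,\E[X_zX_w]\,dz\,dw\to0 .
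\end{equation}
Choose $R\ge1$ with $A\subset RB$, so that $|X_z|\le C\,\1\{d(z,\gamma)\le Rr\}$. By (S2), the pairs with $|z-w|\le\delta$ contribute $O(\delta^{2-\beta})$ to \eqref{goal}.

Let $|z-w|>\delta$, fix a large $L>R$, and let $r$ be small. Let $T_z$ be the hitting time of $z+LrB$. By symmetry it suffices to treat the event $\{T_w<T_z<\infty\}$. Define $X_w'$ like $X_w$, with $\gamma[0,T_z]$ in place of $\gamma$. At time $T_z$ either $z$ has been cut off, and then $X_z=0$, or its distance from the boundary of the remaining domain is $Lr$. So Lemma \ref{onepoint} gives
$$\big|\E[X_z\mid\gamma[0,T_z]]\big|\le\eta(L)\,L^{-\beta},\qquad\text{where }\eta(L)\to0\text{ as }L\to\infty .$$
Together with (S2) this yields
$$\big|\E[X_w'X_z;\,T_w<T_z<\infty]\big|\le C\eta(L)L^{-\beta}\,\P\big(d(w,\gamma)\le Rr,\ T_z<\infty\big)\le C_\delta\,\eta(L)\,r^{2\beta}.$$

If $X_w\ne X_w'$ on our event, then $w$ belongs to the set $Q_r$ of those points of $Q$ which lie within distance $Lr$ of both $\gamma(s)$ and $\gamma(t)$ for some $s<t$ with $\diam\gamma[s,t]\ge\delta/2$. So replacing $X_w$ by $X_w'$ changes \eqref{goal} by at most
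\begin{equation}\label{return}
C\,r^{-2\beta}\,\E\big[\L(Q_r)\,\L(\gamma(Rr)\cap Q)\big].
\end{equation}
Choose a random time $t_0$ after which $\gamma$ stays outside $Q(1)$. Divide $[0,t_0]$ into finitely many intervals $I_j$ with $\diam\gamma(I_j)<\delta/2$. Each point of $Q_r$ belongs to at least two of the sets $\gamma(I_j)(Lr)$. Hence, by (S3), almost surely
$$\L(Q_r)\le\sum_j\L\big(\gamma(I_j)(Lr)\big)-\L\big(\gamma[0,t_0](Lr)\big)=o(r^\beta).$$
By the moment bounds, \eqref{return} tends to zero. Letting $r\to0$, $L\to\infty$ and $\delta\to0$, in this order, we obtain \eqref{goal}.
\end{proof}

\subsection{The anisotropic content of the percolation cluster}
\begin{lems}\label{gasket}
The gasket $F$ of CLE$_6$ in $\HH$ satisfies \eqref{M} with $\beta=5/48$ and $\M(A)=(\Cap A)^\beta$.
\end{lems}

\begin{proof}
Put $\xi_z(r,A):=(r\Cap A)^{-\beta}I_z(F,rA)$. By (P1) and (S5), the probability that the gasket meets a closed Jordan domain depends only on the conformal modulus of the complementary annulus.  From (P1), \eqref{koebe} and Lemma \ref{annulus} we therefore get, for the gasket in any simply connected domain $G$,
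\begin{equation}\label{gone}
\E\,\xi_z(r,A)=\big(\sqrt{3/2}+o(1)\big)\,R_G(z)^{-\beta},\qquad\text{uniformly as }r/R_G(z)\to0 .
\end{equation}

Upper bounds are taken from the lattice model. (We may apply the convergence theorem in a disc, since a M\"obius map changes only the constants on compact sets.) If $F$ meets the inner disc of an annulus, then the approximating configurations have an open crossing of a slightly smaller annulus, since a closed circuit would force a surrounding loop. For an annulus with ratio of radii $\rho$ this has probability at most $C\rho^\beta$. If a loop crosses the annulus, then there are both an open and a closed crossing. By Harris' inequality this has probability at most $C\rho^{2\beta}$. Events in disjoint annuli are independent. In particular, for $z,w$ in a compact set and all small $r_1,r_2$,
\begin{equation}\label{gtwo}
\E\big[\xi_z(r_1,A_1)\,\xi_w(r_2,A_2)\big]\le C\,|z-w|^{-2\beta}.
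\end{equation}
(If one of the radii is at least a fixed multiple of $|z-w|$, use only the crossing at the other point.)

For $r'\le r$ put $X_z:=\xi_z(r,A)-\xi_z(r',B)$. We claim that for $f\in C_c(\HH)$
\begin{equation}\label{ggoal}
\iint f(z)f(w)\,\E[X_zX_w]\,dz\,dw\to0\qquad\text{as }r\to0,\text{ uniformly in }r'\le r .
\end{equation}
By \eqref{gtwo}, the pairs with $|z-w|\le\delta$ contribute $O(\delta^{2-2\beta})$. Let $|z-w|>\delta$, with $\delta$ small. Let $\mathcal G$ be the $\sigma$-algebra generated by the loops which are not contained in the open disc $O$ of radius $\delta/2$ around $z$. For small $r$ the variable $X_w$ is $\mathcal G$-measurable. Fix a large $L$, and let $E\in\mathcal G$ be the event that one of these loops meets $z+LrB$.

Outside $E$ there are two possibilities. Either one of these loops surrounds $z$, and then $X_z=0$. Or, by (P2), $F$ agrees near $z$ with the gasket of a CLE$_6$ in a $\mathcal G$-measurable domain $G$ with $R_G(z)\ge Lr$. In both cases \eqref{gone} gives
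$$\big|\E[X_z\mid\mathcal G]\big|\le\eta(L)\,\E[\xi_z(r,B)\mid\mathcal G],\qquad\text{where }\eta(L)\to0\text{ as }L\to\infty .$$
By \eqref{gtwo}, $|\E[X_zX_w;E^c]|\le C_\delta\,\eta(L)$.

On $E$ a loop crosses the annulus around $z$ with radii $Lr$ and $\delta/2$. Combine this with the open crossing around $z$ up to radius $Lr$ and the open crossing around $w$ up to radius $\delta/2$. The three annuli are disjoint, so
$$\E\big[|X_zX_w|;E\big]\le C\,(Lr)^{-\beta}\,(Lr/\delta)^{2\beta}\,\delta^{-\beta}\to0\qquad(r\to0).$$
This proves \eqref{ggoal}.

For $A=B$ it shows that $r^{-\beta}V_F(f,rB)$ converges in $L^2(\P)$. The limits are positive and linear in $f$, so they define a random Radon measure $\mu$. By \eqref{gone} its mean has density $\sqrt{3/2}\,(2\operatorname{Im}z)^{-\beta}$, so $\mu$ is not a.s.\ zero. For general $A$, \eqref{ggoal} with $r'=r$ gives \eqref{M}.
\end{proof}

Lemmas \ref{onepoint}, \ref{slecontent} and \ref{gasket} complete the proof of Theorem \ref{main}.

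\section{Examples}
We first test Theorem \ref{general} on two sets for which the answer is evident.

\begin{examp}
For a single point, $\beta=2$ and $\M(A)=\L(A)/\pi$. Since $\L(A_{l,\ep})=\pi(1+\ep^2+O(\ep^4))$, we get $\M_l=1$, $\nu=0$ and $c_0=1/\pi$. The mass of $\mu$ is $\pi$, so the total fractal Gauss curvature is $1$.

For a straight line, $\beta=1$ and $\M(A)$ is the perimeter of $A$ divided by $2\pi$. This gives $\M_l=(1+l^2)/4$ and $\nu(\omega_l)=l^2=\omega_l(0)$. Hence $\nu=\delta_0$ and $c_0=0$.
\end{examp}

\begin{examp}
The constant $c_0$ in Theorem \ref{main} is the limiting ratio of $r^2$ times the local Euler characteristic of $F(r)$ to its area. The values are as follows.
$$
\begin{array}{lcc}
 & D & c_0\\[1mm]
\text{SLE}_{8/3}\text{ (conjectured limit of self-avoiding walk)} & \dfrac43 & \dfrac{4-6\ln2}{9\pi}\approx-0.00562\\[3mm]
\text{SLE}_6\text{ (percolation interface)} & \dfrac74 & \dfrac{9-16\ln2}{64\pi}\approx-0.01040\\[3mm]
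\text{CLE}_6\text{ gasket (percolation cluster)} & \dfrac{91}{48} & \dfrac{5\,(101-192\ln2)}{9216\,\pi}\approx-0.00554
\end{array}
$$
All three are negative. In particular, the normalization $r^D$ is the correct one for the Gauss curvature, even for the simple curve SLE$_{8/3}$.
\end{examp}

\begin{examp}
Corollary \ref{caplaw} restricts the possible dimensions. Suppose that $F$ has anisotropic content with $\M=\Cap^\beta$. The density of $\nu$ must be nonnegative near $\phi=\pi$, so $D\ge1$. Suppose in addition that $U=\C$ and that $F$ is connected and contained in a fixed disc. Then the Euler characteristic of $F(r)$ is at most $1$, and Theorem \ref{general} (ii) gives $c_0\le0$. Therefore
$$D\ge4-4\ln2\approx1.227 .$$
\end{examp}

\end{document}
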